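\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\m}{{\bf m}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\eproof}{$\Box$\medskip}

\begin{document}

\title{\bf Homotopical rigidity of the Bers boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the homotopy theory of the closure of a Bers slice, and of other deformation spaces of hyperbolic 3-manifolds. We prove that in complex dimension at least two the Bers boundary cannot be moved: a homotopy of an open subset of the boundary, within the closure, that starts at the inclusion is constant. In particular the Bers compactification of Teichm\"uller space is not contractible and does not have the homotopy type of a CW complex.
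\end{abstract}

\section{Introduction}

Let $X$ be a hyperbolic Riemann surface of finite type. The {\em Bers slice} $B_X$ consists of the quasifuchsian manifolds that have $X$ as one side of their conformal boundary. It is a copy of Teichm\"uller space, and Bers \cite{Bers} realized it as a bounded domain in the space $Q(X)$ of holomorphic quadratic differentials. Its closure $\overline{B_X}$ is the {\em Bers compactification}.

For closed $X$, Bridgeman, Bromberg and Vargas Pallete \cite{BBV} proved that the Weil-Petersson gradient flow of renormalized volume contracts $B_X$ to the Fuchsian point, however intricate the boundary may be. It is natural to ask whether this contraction, or any other, can be carried out on the closure. In complex dimension one the closure is a disk, by a theorem of Minsky \cite{Min}. We show that in every higher dimension the answer is no, and that no piece of the boundary can be moved at all.

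\begin{theorem}\label{main}
Suppose that $\dim_\C B_X\ge 2$, and let $W$ be an open subset of $\partial B_X$. If $H\colon W\times[0,1]\to\overline{B_X}$ is continuous and $H_0$ is the inclusion, then $H_\tau$ is the inclusion for every $\tau$.
\end{theorem}

\begin{corollary}\label{cor}
The Bers compactification is contractible if and only if its complex dimension is at most one. In dimension at least two it is not homotopy equivalent to a CW complex, and a homotopy equivalence between two such compactifications restricts to a homeomorphism between their boundaries.
\end{corollary}

In particular no reparameterization of the gradient flow extends to a contraction of $\overline{B_X}$.

\subsection{Other deformation spaces}

Let $N$ be a compact hyperbolizable 3-manifold whose boundary components have genus at least two. Let $S$ be a non-empty union of these components and $X$ a conformal structure on $\partial N-S$. As in \cite{BBV}, $CC(N;S,X)$ is the space of convex cocompact structures on $N$ with conformal boundary $X$ on $\partial N-S$. It lies in the space $AH(N)$ of discrete faithful representations. A {\em maximal cusp} is a boundary point obtained by pinching a pants decomposition of $S$.

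\begin{theorem}\label{general}
Assume that $\partial N-S$ is incompressible and let $\cD=CC(N;S,X)$.
\begin{enumerate}
\item Every self-map of $\overline\cD$ homotopic to the identity fixes all maximal cusps. If $\partial N$ is incompressible and $(N;S)$ is relatively acylindrical, then $\overline\cD$ is not contractible.
\item If $S=\partial N$ is connected, then every homotopy in $AH(N)$ of an open subset of $\partial\cD$ that starts at the inclusion is constant.
\end{enumerate}
\end{theorem}

The first part applies to the spaces that the flow of \cite{BBV} contracts, when $\partial N$ is incompressible. The second applies, for example, to the boundary of Schottky space.

Much is known about the local topology of these closures. Kerckhoff and Thurston \cite{KT} showed that the natural map between two Bers slices need not extend to the boundary. Bromberg \cite{Brm} and Magid \cite{Mag} showed that spaces of Kleinian surface groups are not locally connected. Brock, Bromberg, Canary and Minsky \cite{BBCM} showed that, for closed surfaces, $\overline{B_X}$ is locally connected at maximal cusps, and their paper surveys further results and conjectures. Local pathology of this kind does not obstruct a contraction, since the cone on any compact space is contractible. We know of no earlier work that decides whether $\overline{B_X}$ is contractible in any dimension above one.

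\subsection{The limiting model}

We give an informal account of the proof. When a deformation space is magnified near a maximal cusp, it converges to a Maskit slice $\cM$, which is periodic under integer translations. Suppose there are two coordinates $(x,y)$. The points $(\infty,y)$ then represent boundary groups in which one curve is parabolic.

Suppose that for $y$ in a disk, a piece of $\cM$ in the $x$-plane is fenced in by a loop of representations that are not discrete and faithful. We call this a {\em pocket}. Its translates accumulate on $(\infty,y)$. A homotopy cannot take a point across a fence. By continuity it cannot take $(\infty,y)$ to a value of $y$ at which the pocket is empty.

One pocket need not stop a homotopy, since it may block the way on one side only. A {\em trap} is a finite family of pockets that block all sides of the same point, and the main work is to build one. We start from an explicit triangular pocket. The Maskit slice contains small copies of itself, and these give pockets that block every direction, but at unrelated places. In a copy where the fibers are slightly tilted, the lattice of periods projects to an almost dense subset of the base. We use it to bring the pockets together.

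The use of bounded components of a periodic slice, repeated by Dehn twisting, is due to Bromberg \cite{Brm}. Magnification at a cusp by Dehn filling goes back to J\o rgensen and to \cite{KT}; see also Miyachi \cite{Miy}. The final obstruction is the one familiar from the two-sided comb space, and from Czuba's criteria for non-contractibility of continua \cite{Cz}.

\section{Deformation spaces}

Surfaces are oriented and of finite type, and we do not distinguish punctures from boundary curves. The {\em complexity} of a surface is the number of curves in a pants decomposition. Two of these curves are {\em adjacent} if they lie on a common pair of pants.

\subsection{Slices and maximal cusps}

Let $N$ be an oriented pared 3-manifold with non-abelian fundamental group, and let $\partial_0N$ be the complement in $\partial N$ of the parabolic locus. Representations into ${\rm PSL}(2,\C)$ are taken up to conjugacy and are required to be parabolic on that locus.

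Let $S$ be a union of components of $\partial_0N$, none a pair of pants. Assume that the other components are incompressible and fix a conformal structure $X$ on them. The {\em slice} $\cD\subset AH(N)$ consists of the geometrically finite structures on $N$ with exactly the prescribed cusps and with conformal boundary $X$ on $\partial_0N-S$. It is a complex manifold covered by the Teichm\"uller space of $S$. Bers slices and the spaces in Theorem \ref{general} are examples.

Let $\cX$ be the set of representations whose restriction to each component $X_i$ of $X$ is the holonomy of a projective structure on $X_i$ whose Schwarzian has sup-norm less than $2$. Holonomy is an injective immersion on $Q(X_i)$, so $\cX$ is an analytic space. Put $\cK=\cX\cap AH(N)$. Nehari's bound gives $\overline\cD\subset\cK$, and $\cD$ is open in $\cX$ by Marden's stability theorem \cite{Mar}. If $X$ is empty then $\cK=AH(N)$. We write $\partial\cD=\overline\cD-\cD$.

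Let $P$ be a pants decomposition of $S$ such that adding $P$ to the parabolic locus gives a pared manifold. Its geometrically finite structure $\rho_0$ with conformal boundary $X$ is the {\em maximal cusp with curves $P$}. It lies in $\partial\cD$. Near $\rho_0$ each $c\in P$ has a small complex length $\lambda_c$, defined up to sign by $\tr c=\pm2\cosh(\lambda_c/2)$. The function $t_c=\lambda_c^2$ is holomorphic.

\begin{lemma}\label{coords}
The functions $(t_c)_{c\in P}$ are holomorphic coordinates on $\cX$ near $\rho_0$.
\end{lemma}

\pf As $\rho_0\in\overline\cD$, the dimension of $\cX$ at $\rho_0$ is at least $|P|$. So it suffices to show that $dt$ is injective on the Zariski tangent space. A vector in the kernel is a cohomology class that preserves all parabolics to first order. For a geometrically finite group such a class is induced by a Beltrami differential $\mu$ on the conformal boundary (see \cite[Theorem 8.44]{Kap} and its proof).

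On each $X_i$ the class is also tangent to $Q(X_i)$. Holonomy is an immersion on the space of all projective structures \cite{Hub,Luo}, so $\mu$ is infinitesimally trivial on $X_i$. The rest of the conformal boundary consists of thrice-punctured spheres, which are rigid. Hence the class is zero. \eproof

We also need a version of the Chuckrow-J\o rgensen theorem.

\begin{lemma}\label{chuck}
Let $\sigma_n\to\sigma$ be representations of a group $G$, where the $\sigma_n$ have discrete torsion-free image and $\sigma$ has non-abelian image. If each $g\ne1$ has $\sigma_n(g)\neq1$ for large $n$, then $\sigma$ is discrete and faithful.
\end{lemma}

\pf Fix $g_1,g_2$ whose images under $\sigma$ do not commute. If the conclusion fails, there is $g\neq 1$ with $\sigma(g)$ as close to the identity as we like. For large $n$, J\o rgensen's inequality forces the non-trivial element $\sigma_n(g)$ to commute with both $\sigma_n(g_j)$. These then commute with each other, a contradiction. \eproof

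\subsection{Maskit slices}

Let $Z$ be a surface with a pants decomposition $P$. If $Z$ is disconnected, a representation means one for each component. Suppose that each $\rho(c)$, $c\in P$, is parabolic or nearly so. Then $\rho(c)=\exp A_c$ for a unique traceless $A_c$ with small eigenvalues $\pm\lambda_c/2$.

For $w\in\C^P$ the {\em twist} $\tw_w\rho$ is obtained by inserting $\exp(w_cA_c)$ each time a loop crosses $c$. For $\m\in\Z^P$ it equals $\rho\circ D^\m$, where $D^\m$ is a product of Dehn twists. Since $\exp(2\pi iA_c/\lambda_c)$ is trivial in ${\rm PSL}(2,\C)$,
\begin{equation}\label{twist}
\rho\circ D^{-\m}=\tw_w\rho\qquad\mbox{if }(m_c+w_c)\lambda_c=\pm2\pi i\mbox{ for all }c\in P.
\end{equation}

Let $\cR=\cR(Z,P)$ be the set of representations in which $P$ and $\partial Z$ are parabolic and every pair of pants has non-abelian image. Each of these images is conjugate to the lattice $\Gamma(2)<{\rm PSL}(2,\R)$. Twisting is a simply transitive action of $\C^P$ on $\cR$, and we write $\cR=\{\sigma_z\mid z\in\C^P\}$. The two pants groups that meet along a lift of $c$ have tangent limit circles, and we normalize so that these circles coincide exactly when $z_c$ is real.

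The {\em Maskit slice} $\cM\subset\cR$ is the slice for $Z\times[0,1]$ with parabolic locus $(\partial Z\times[0,1])\cup(P\times\{0\})$ and $S=Z\times\{1\}$. Let $\cN\subset\cR$ be the set of representations that are not discrete and faithful. For this slice $\cX=\cR$ and $\cK=\cR-\cN$. We use three standard facts (see \cite{Mas,Kra,Ser} for these coordinates).

\begin{enumerate}
\item[(M1)] The sets $\cM$ and $\cN$ are disjoint, open and invariant under $\Z^P$. If some $z_c$ is real then $z\in\cN$. Indeed, the two pants groups then lie in one copy of ${\rm PSL}(2,\R)$, and a lattice cannot have infinite index in a discrete group.

\item[(M2)] For $z\notin\cN$, the relative position of the two circles determines whether the cusp $c$ is on the top or the bottom of the quotient manifold. We choose the direction of twisting so that it is on the bottom when $\Im z_c>0$. By the density theorem \cite{BCM}, each point of $\cR-\cN$ is a limit of geometrically finite points of $\cR$ with no further parabolics. Therefore
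$$\overline\cM=\{z\notin\cN\mid \Im z_c>0\mbox{ for all }c\in P\}.$$

\item[(M3)] For $Q\subset P$ let $Z_Q$ be the union of the components of $Z-(P-Q)$ that meet $Q$. Restriction to $Z_Q$ is the coordinate projection $\C^P\to\C^Q$. Every point of $\cM(Z_Q)$ is the restriction of a point of $\cM(Z)$. By the Klein-Maskit combination theorems it suffices to give the other coordinates large imaginary parts.
\end{enumerate}

\section{Taking limits at a maximal cusp}

Fix a slice $\cD$ and a maximal cusp $\rho_0$ with curves $P$. The restriction of $\rho_0$ to $S$ is a point $z^0\in\cR(S,P)$. For $c\in P$ and $m\in\Z$ put
$$\theta_{c,m}(\zeta)=\frac{-4\pi^2}{(m+\zeta-z^0_c)^2}.$$
Let $\psi_\m(z)$ be the point of $\cX$ with coordinates $t_c=\theta_{c,m_c}(z_c)$. We write $\m\to\infty$ when $\min|m_c|\to\infty$. On any compact set $\psi_\m$ is defined and injective for large $\m$, and $\psi_\m\to\rho_0$.

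\begin{theorem}\label{limit}
\begin{enumerate}
\item If $K\subset\cM(S)$ is compact, then $\psi_\m(K)\subset\cD$ for large $\m$.
\item Let $Q\subset P$ with $S_Q$ connected, and let $K\subset\cN(S_Q)$ be compact. There are a neighborhood $U$ of $\rho_0$ and a number $M$ with the following property. If $z\in K$ and $|m_c|\ge M$, then no point of $\cK\cap U$ has $t_c=\theta_{c,m_c}(z_c)$ for all $c\in Q$.
\item The point $\rho_0$ is a limit of other maximal cusps, whose curves may be given any prescribed topological type.
\end{enumerate}
\end{theorem}

We use the filling theorem in the following form (see \cite[Theorem 2.5]{Brm} and \cite{FPS}). Choose slopes on some rank two cusps of a geometrically finite manifold $\hat M$. If the slopes are long enough, the filled manifold has a hyperbolic structure with the same end invariants, in which the cores are geodesics. As the slopes tend to infinity these structures converge geometrically to $\hat M$. Their holonomies, pulled back to $\pi_1\hat M$, converge to that of $\hat M$.

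\medskip

\pf Let $z$ be a point of $\cM(S)$ or one of its maximal cusps. The components of $S-P$ appear as totally geodesic thrice-punctured spheres on the convex core boundary for $\rho_0$, and on the bottom of the convex core for $\sigma_z$. Remove the Fuchsian ends that they bound and glue the two manifolds.

The result is a geometrically finite structure $\hat\rho_z$ on the complement of a copy of $P$ pushed into the interior of $N$. Its holonomy is $\rho_0$ below this link and $\sigma_z$ above it. Orient the meridians $\mu_c$ so that loops above the link are obtained from loops below by inserting $\mu_c$. Then $\hat\rho_z(\mu_c)=\exp(w_cA_c)$ with $w=z-z^0$.

Filling along the slopes $\mu_cc^{m_c}$ gives back $N$. The quotient map $q_\m$ on fundamental groups is the identity below the link and is $D^{-\m}$ on the upper copy of $S$. Let $\Phi_\m(z)$ be the holonomy of the filled structure. Then $\Phi_\m(z)\circ q_\m\to\hat\rho_z$, and so
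\begin{equation}\label{fill}
\Phi_\m(z)\to\rho_0\qquad\mbox{and}\qquad\Phi_\m(z)\circ D^{-\m}\to\sigma_z\ \mbox{ on }S.
\end{equation}
Any pants decomposition $P'$ with no curve in common with $P$ gives a maximal cusp $z$ of $\cM(S)$. Then $\Phi_\m(z)$ is a maximal cusp of $\cD$ with curves $D^{-\m}P'$. This proves (3).

Now let $z\in\cM(S)$, so that $\Phi_\m(z)\in\cD$. In the filled structure $\mu_c$ commutes with $c$, so its holonomy is $\exp(w'_cA_c)$ with $w'_c\to w_c$. The filled slope bounds a disk that meets the core once, which gives the Dehn surgery equation
$$(m_c+w_c')\lambda_c=\pm2\pi i.$$
(A higher multiple of $2\pi i$ would produce extra parabolics in the geometric limit.) Hence $\Phi_\m(z)=\psi_\m(z^0+w')$, and $\psi_\m^{-1}\Phi_\m(z)\to z$.

The point $\Phi_\m(z)$ is determined by its conformal boundary, so it is defined and continuous on all of $\cM(S)$. If $z_n\to z$, then $\Phi_{\m_n}(z_n)$ and $\Phi_{\m_n}(z)$ are conjugate by quasiconformal maps whose dilatations tend to one. They therefore have the same limits as $\m_n\to\infty$. Thus $\psi_\m^{-1}\Phi_\m$ converges to the identity uniformly on compact sets. By Brouwer's theorem its image eventually contains $K$, which proves (1).

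Suppose that (2) fails along sequences $\rho_n\to\rho_0$ in $\cK$, $z_n\to z\in K$ and $\m_n\to\infty$. We extend $\m_n$ from $Q$ to $P$ so that it still tends to infinity. By (\ref{twist}), on $S_Q$ we have
$$\rho_n\circ D^{-\m_n}=\tw_{z_n-z^0}\rho_n\to\sigma_z.$$
Let $g\in\pi_1S_Q$ be non-trivial. Applying (\ref{fill}) to any point of $\cM(S)$ shows that $D^{-\m_n}g$ is non-trivial in $\pi_1N$ for large $n$. By Lemma \ref{chuck}, $\sigma_z$ is discrete and faithful, contradicting $z\in\cN(S_Q)$. \eproof

\section{Pockets and traps}

A {\em fibered slice} is a triple $(Z,P,p)$, where $Z$ is connected of complexity $d\geq2$ and $p\colon\cR(Z,P)\to\C^{d-1}$ is a surjective affine map. A {\em pocket over} a compact set $E\subset\C^{d-1}$ is a bounded open set $\Omega\subset\cR$ with
$$\partial\Omega\cap p^{-1}(E)\subset\cN.$$
The pocket is {\em occupied} at $v$ if $\Omega\cap p^{-1}(v)$ meets $\cM$. It is {\em empty} at $v$ if $\overline\Omega\cap p^{-1}(v)\subset\cN$. Since $\cM$ and $\cN$ are open, all three conditions persist under small changes of $E$, $v$ and $p$.

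Let $d=2$. A {\em trap} is a closed disk $E$ together with finitely many pockets over $E$ such that
\begin{itemize}
\item every pocket is occupied at the center of $E$, and
\item at each point of $\partial E$ some pocket is empty.
\end{itemize}

Let $z_*$ be a maximal cusp of $\cM(Z,P)$ with curves $P'$, and let $\psi_\m$ be the maps of the previous section. We call $(Z,P',p')$ a {\em limit} of $(Z,P,p)$ at $z_*$ if there are $\m_n\to\infty$ and affine automorphisms $\alpha_n$ of $\C^{d-1}$ such that $\alpha_n\circ p\circ\psi_{\m_n}\to p'$ locally uniformly.

\begin{lemma}\label{compute}
Write $dp=\sum_{c\in P'}\beta_c\,dt_c$ at $z_*$, with $\beta_c\in\C^{d-1}$.
\begin{enumerate}
\item If $d=2$, every non-zero map $r_1\beta_1z_1+r_2\beta_2z_2$ with $r_1,r_2\in\R$ is a limit. The linear part of $\alpha_n$ can be chosen independently of $r_1$ and $r_2$.
\item For some $c\in P'$ the projection that forgets $z_c$ is a limit.
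\end{enumerate}
In both cases $\alpha_n^{-1}$ converges to the constant $p(z_*)$.
\end{lemma}

\pf Expanding $\theta_{c,m}$ gives, uniformly on compact sets,
$$p\psi_\m(z)-p\psi_\m(0)=8\pi^2\sum_c m_c^{-3}\left(\beta_cz_c+o(1)\right).$$
For (1) take $m_c=\lfloor nr_c^{-1/3}\rfloor$, or $m_c=n^2$ if $r_c=0$, and multiply by $n^3/8\pi^2$. For (2), the $\beta_c$ span $\C^{d-1}$, so we can omit one and keep a basis. Take $m_c=n^2$ for the omitted curve and $n$ for the others. \eproof

\begin{lemma}\label{transfer}
Let $\Omega$ be a pocket over $E$ for a limit of $(Z,P,p)$. For large $n$, $\psi_{\m_n}(\Omega)$ is a pocket over $\alpha_n^{-1}(E)$ for $(Z,P,p)$. If $\Omega$ is occupied at $v$, or empty on a compact set $C$, then for large $n$ its image is occupied at $\alpha_n^{-1}(v)$, or empty on $\alpha_n^{-1}(C)$. In particular, if a limit has a trap then so does $(Z,P,p)$.
\end{lemma}

\pf Write $\psi_n=\psi_{\m_n}$. Choose a compact neighborhood $E'$ of $E$ over which $\Omega$ is still a pocket. For large $n$ the boundary of $\psi_n(\Omega)$ is $\psi_n(\partial\Omega)$. The part of it over $\alpha_n^{-1}(E)$ lies in the image of the compact set $\partial\Omega\cap(p')^{-1}(E')$, and hence in $\cN$ by Theorem \ref{limit}(2). Emptiness is treated in the same way.

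Suppose $z\in\Omega\cap\cM(Z,P')$ and $p'(z)=v$. As $p'$ is a submersion, there are $z_n\to z$ with $\alpha_np\psi_n(z_n)=v$. By Theorem \ref{limit}(1), $\psi_n(z_n)\in\cM(Z,P)$ for large $n$. \eproof

\section{A trap in complexity two}

\subsection{Two explicit families}

We describe two surfaces $F$, each with pants decompositions $P=\{\gamma,\gamma'\}$ and $P'=\{\delta_1,\delta_2\}$ and a constant $h$. Put
$$a^x=\begin{pmatrix}1&2x\\0&1\end{pmatrix},\quad b^y=\begin{pmatrix}1&0\\2y&1\end{pmatrix},\quad f_1=xy,\quad f_2=(x+h)(y-h).$$

\medskip\noindent{\bf The two-holed torus, $h=1$.} Puncture $\R^2/\Z^2$ at $(0,0)$ and $(\frac12,\frac12)$. Let $\gamma,\gamma'$ be the horizontal curves and $\delta_1,\delta_2$ the vertical curves with coordinate $\frac14,\frac34$. The fundamental group is free on $\gamma,\gamma',\delta_1$. The peripheral classes are $\gamma\gamma'^{-1}$ and $\gamma'\delta_1\gamma^{-1}\delta_1^{-1}$, and $\delta_2=\gamma\gamma'^{-1}\delta_1$. The family $\cR(F,P)$ is
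$$\gamma\mapsto a,\qquad\gamma'\mapsto b,\qquad\delta_1\mapsto b^ya^x.$$
Then $\delta_2$ is conjugate to $b^{y-1}a^{x+1}$, so $\tr\delta_j=2+4f_j$.

\medskip\noindent{\bf The five-holed sphere, $h=\frac12$.} Take standard peripheral generators with $e_1e_2e_3e_4e_5=1$. Let $\gamma=e_1e_2$, $\gamma'=e_4e_5$, $\delta_1=e_1e_5$ and $\delta_2=e_2e_4$. The family is
$$e_1\mapsto a^{-x}ba^{x},\qquad e_2\mapsto a^{-x-h}ba^{x+h},\qquad e_3\mapsto a^{-1}b,$$
$$e_4\mapsto b^{y-h}a^{-1}b^{h-y},\qquad e_5\mapsto b^ya^{-1}b^{-y}.$$
Here $\gamma\mapsto a$ and $\gamma'\mapsto b^{-1}$. For a matrix $g=(g_{ij})$ of determinant one, $\tr(bga^{-1}g^{-1})=2-4g_{11}^2$. Taking $g=a^xb^y$ and $g=a^{x+h}b^{y-h}$ gives $\tr\delta_j=2-4(1+4f_j)^2$.

\medskip

In both cases we orient $F$ so that $(x,y)$ are the twist coordinates $(z_\gamma,z_{\gamma'})$. There are orientation-preserving homeomorphisms of $F$ taking $(\delta_1,\delta_2)$ to $(\gamma,\gamma')$ and to $(\gamma',\gamma)$. So we may also use $(x,y)$, in either order, as coordinates on $\cR(F,P')$.

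\begin{lemma}\label{walls}
If $f_1$ or $f_2$ lies in $(-h,0]$, then $(x,y)\in\cN$. The maximal cusp with curves $P'$ is
$$z_*=(-\bar y_*,y_*),\qquad y_*=h/2+i\sqrt{h-h^2/4}.$$
\end{lemma}

\pf If $f_j=0$ then $x$ or $y$ is real and (M1) applies. If $f_j\in(-h,0)$ then $\delta_j$ is elliptic, except when $F$ is planar and $f_j=-\frac14$. In that case $g_{11}=0$, so two of the $e_i$ have commuting images and the representation is not faithful.

It follows that if $\delta_1$ and $\delta_2$ are parabolic in a discrete faithful representation, then $f_1=f_2=-h$. The only solution with positive imaginary parts is $z_*$. \eproof

Near $z_*$, solving $\tr\delta_j=-2\cosh(\lambda_j/2)$ gives in both cases
\begin{equation}\label{ft}
f_j=-h\cosh^2(h\lambda_j/4)=-h-\frac{h^3}{16}\,t_j+O(t_j^2).
\end{equation}
Let $q=\bar y_*/y_*$. It equals $e^{-2\pi i/3}$ or $-(3+i\sqrt7)/4$, so it has modulus one and is neither real nor purely imaginary. At $z_*$ we have $df_1=y_*(dx-q\,dy)$ and $df_2=y_*(dy-q\,dx)$. Hence, for a constant $\kappa\neq0$ and every $s\in\C$,
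\begin{equation}\label{slope}
dy+s\,dx=\kappa\left((q+s)\,dt_1+(1+sq)\,dt_2\right).
\end{equation}
We write $\cF_s$ for the fibered slice $(F,P,y+sx)$.

\subsection{The triangular pocket}

Let $O=\{y\mid\Im y>0,\ |y|^2<h,\ |y-h|^2<h\}$. For $y\in O$ let $\Delta(y)$ be the open triangle with vertices $0$, $-h$ and $-\bar y$. Put
$$T=\{(x,y)\mid y\in O,\ x\in\Delta(y)\}.$$

\begin{prop}\label{pocket}
In $\cF_0$ the set $T$ is a pocket over every compact subset of $O$. It is occupied at some point of $O$ and empty at another.
\end{prop}

\pf On the base of $\Delta(y)$ the coordinate $x$ is real. On the other two sides $f_1\in[-|y|^2,0]$ and $f_2\in[-|y-h|^2,0]$ respectively. So $T$ is a pocket by (M1) and Lemma \ref{walls}. The compact set $[-h,0]\times\{h/2\}$ lies in the open set $\cN$, so $T$ is empty at points of $O$ near $h/2$.

It remains to find a point of $T\cap\cM$. The triangle $\Delta(y)$ is given by the inequalities
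$$\Im x>0,\qquad\Im f_1<0,\qquad\Im f_2>0.$$
Apply Theorem \ref{limit}(1) at $z_*$ to any $z\in\cM(F,P')$, with $\m=(n,-n)$. For large $n$ the point $(x,y)=\psi_\m(z)$ lies in $\cM$. The cusps $\delta_j$ of $z_*$ are on top, so $w=z-z^0$ has $\Im w_j>0$ by (M2). By (\ref{ft}), for a constant $C>0$,
$$f_j=-h+Cm_j^{-2}-2Cw_jm_j^{-3}+O(n^{-4}).$$
So the three inequalities hold for large $n$.

We must also check that $y\in O$. We have
$$f_1=(x+\bar y)y-|y|^2,\qquad f_2=(x+\bar y)(y-h)-|y-h|^2.$$
Both imaginary parts are $O(n^{-3})$, and $y_*$ and $y_*-h$ are independent over $\R$. Hence $x+\bar y=O(n^{-3})$. Therefore $|y|^2$ and $|y-h|^2$ are both $h-Cn^{-2}+O(n^{-3})$, which is less than $h$ for large $n$. \eproof

\subsection{Assembling the trap}

We first block every direction, allowing the pockets to lie over different disks.

\begin{lemma}\label{pieces}
There are $\epsilon>0$, finitely many closed arcs $C_i$ covering the circle $|v|=\epsilon$, points $v_i\in\C$ and sets $\Omega_i$ with the following property. In $\cF_0$, $\Omega_i$ is a pocket over the closed disk of radius $\epsilon$ about $v_i$, it is occupied at $v_i$, and it is empty on $v_i+C_i$.
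\end{lemma}

\pf Let $\Sigma\subset O$ be the relatively closed set where $T$ is not empty, and $\Sigma_0$ the set where it is occupied. A point of $\overline T-\cN$ over $O$ lies in $T$, and so in $\overline\cM$ by (M2). Hence $\Sigma_0$ is dense in $\Sigma$.

As $O$ is connected, Proposition \ref{pocket} gives a point $y_1\in O\cap\partial\Sigma$. Let $B$ be the open disk of radius $R$ about $y_1$, where the closed disk of radius $2R$ lies in $O$. Call a vector $v$ with $|v|<R$ {\em blocked} if, for some $y\in\Sigma_0\cap B$, the pocket $T$ is empty at $y+v$ or at $y-v$. If $v$ is not blocked, the density of $\Sigma_0$ gives
$$(\Sigma\cap B)\pm v\subset\Sigma.$$

Suppose that unblocked vectors $v_n\to0$ have limiting direction $e$. Iterating the inclusion shows that $\Sigma$ contains every chord of $B$ parallel to $e$ that meets $\Sigma$. If this held for two independent directions, $\Sigma$ would contain a neighborhood of $y_1$, which it does not. Since $q$ is not real, there is therefore $\epsilon<R$ such that for each $v$ with $|v|=\epsilon$, either $v$ or $v/q$ is blocked.

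For each such $v$ we get $\omega\in\{\pm1,\pm q\}$ and $v_0\in\C$ with the following property. In the fibered slice $(F,P,\omega y)$, the set $T$ is a pocket over the closed $\epsilon$-disk about $v_0$, occupied at $v_0$ and empty at $v_0+v$. Emptiness is an open condition, so finitely many choices of $(\omega,v_0)$ serve for closed arcs that cover the circle.

By (\ref{slope}) with $s=0$ and Lemma \ref{compute}(1), the maps $\pm z_{\delta_2}$ and $\pm qz_{\delta_1}$ are limits of $\cF_0$, and we may use maps $\alpha_n$ with a common linear part. These limits are copies of the four fibered slices $(F,P,\omega y)$. Apply Lemma \ref{transfer} to all of our pockets with one large $n$. The disks and arcs are all rescaled by the same factor, and the lemma follows. \eproof

\begin{theorem}\label{trap}
The fibered slice $\cF_0$ has a trap.
\end{theorem}

\pf There is $\eta>0$ such that the conclusion of Lemma \ref{pieces} holds in $\cF_s$ whenever $|s|<\eta$, even if each $v_i$ is moved by less than $\eta$. Suppose that
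\begin{equation}\label{tilt}
|s|<\eta\qquad\mbox{and}\qquad0<|\Im s|<\eta|s|.
\end{equation}
The lines $l+s\R$, $l\in\Z$, are then less than $\eta$ apart, and the points of $\Z+s\Z$ on each line are less than $\eta$ apart. So we may assume that $v_i=l_i+sk_i$ with $k_i,l_i\in\Z$. By (M1), the translates $\Omega_i-(k_i,l_i)$ form a trap for $\cF_s$ with center $0$.

It remains to reach such an $s$ from $\cF_0$. By (\ref{slope}) and Lemma \ref{compute}(1), $\cF_{rq}$ is a limit of $\cF_0$ for every real $r$. For the same reason $\cF_s$ is a limit of $\cF_{rq}$ whenever $s$ is a real multiple of
$$\frac{q+rq}{1+rq^2}=\frac{1+r}{\bar q+rq}.$$
This number is real and non-zero for $r=1$, and is not real for $r\neq1$ close to $1$. So we can choose $r$ and $s$ for which (\ref{tilt}) holds. Two applications of Lemma \ref{transfer} give a trap for $\cF_0$. \eproof

\section{Density of pockets and traps}

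To control all the coordinates at once we need some freedom in placing pockets and traps. We begin with a choice of pants decomposition.

\begin{lemma}\label{pants}
A connected surface of complexity at least two has a pants decomposition $P$, with no pair of pants glued to itself, and a subset $Y\subset P$ such that
\begin{enumerate}
\item no two curves of $Y$ are adjacent,
\item every curve of $P-Y$ is adjacent to a curve of $Y$, and
\item every $c\in Y$ is adjacent to a curve $\gamma(c)$ that is adjacent to no other curve of $Y$.
\end{enumerate}
\end{lemma}

\pf We glue blocks, which are pairs of pants or copies of the two surfaces $F$. Call a boundary curve of $F$ {\em covered} if it lies on a pair of pants that contains $\gamma'$. The torus has two covered curves, the sphere has three, and a pair of pants has none. Let $Y$ consist of the copies of $\gamma'$. Conditions (1)--(3) hold provided that each gluing involves a covered curve.

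A chain of $g\ge1$ tori has genus $g$ and two covered boundary curves. Gluing these to each other, or both to one pair of pants, gives genus $g+1$ with zero or one holes.

For the remaining surfaces, start with such a chain or with one five-holed sphere. Attach at most two pairs of pants along covered curves, each adding one hole. Then attach five-holed spheres, each along one of its own covered curves, each adding three holes. \eproof

For the rest of this section $Z$ is connected of complexity at least two and $P$ is any pants decomposition. The map $p$ forgets one coordinate, and $G$ is an open set that meets $p(\cM)$. The next argument is standard in the approximation of boundary groups; compare \cite{Bers,McM}.

\begin{lemma}\label{cusps}
The set $p^{-1}(G)$ contains maximal cusps of $\cM$ whose curves have any prescribed topological type.
\end{lemma}

\pf We may assume that $G$ is a ball. By (M1) the convex set $p^{-1}(G)$ meets both $\cM$ and $\cN$. The representations with a parabolic not conjugate into $P\cup\partial Z$ lie in a countable union of proper analytic subsets. So there is a path in $p^{-1}(G)$ from $\cM$ to $\cN$ that avoids them. Let $z$ be its first point outside $\cM$.

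By (M2) the cusps $P$ of $\sigma_z$ are on the bottom, and the top is a single end. Since $z\notin\cM$, this end is degenerate and has a filling ending lamination $\Lambda$.

Choose pants decompositions $P_n$ of the given type that converge projectively to a measure on $\Lambda$. For large $n$ they have no curve in common with $P$, so they define maximal cusps $z_n$. As $P$ and $\Lambda$ together fill $Z$, Thurston's double limit theorem \cite{Th} gives a subsequence converging to some $z'\in\overline\cM$. By continuity of length \cite{Bro}, $\Lambda$ is unrealized for $z'$, so it is the ending lamination of the top end. The ending lamination theorem \cite{BCM} gives $z'=z$. Hence some $z_n$ lies in $p^{-1}(G)$. \eproof

\begin{prop}\label{dense}
There are a closed ball $E\subset G$ and a pocket over $E$ that is occupied at every point of $E$. If $Z$ has complexity two, there is a trap whose disk lies in $G$.
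\end{prop}

\pf Take a maximal cusp $z_*\in p^{-1}(G)$ whose curves $P'$ are as in Lemma \ref{pants}. By Lemma \ref{compute}(2) there is $c\in P'$ such that the projection $p'$ forgetting $z_c$ is a limit at $z_*$. Choose $c'\in P'$ adjacent to $c$. As no pair of pants is glued to itself, $Z_{\{c,c'\}}$ is one of the two surfaces $F$, with $(c,c')=(\gamma,\gamma')$.

By Proposition \ref{pocket} and (M3), some $z\in\cM(Z,P')$ restricts to a point of $T$. Let $B$ be an open ball about its remaining coordinates. Then $T\times B$ is a pocket over a small ball about $p'(z)$, and it is occupied at $p'(z)$. Lemma \ref{transfer} gives a pocket for $(Z,P,p)$ over a compact subset of $G$, occupied at an interior point. We shrink the set to a ball on which the pocket is occupied.

If $Z$ has complexity two then the limit is $\cF_0$, and we transfer the trap of Theorem \ref{trap}. \eproof

\section{Main Theorem}

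The results in the introduction all follow from one statement about slices.

\begin{theorem}\label{fixed}
Let $\cD$ be a slice for which every component of $S$ has complexity at least two. Let $W\subset\partial\cD$ be open and let $H\colon W\times[0,1]\to\cK$ be continuous, with $H_0$ the inclusion. Then each $H_\tau$ fixes every maximal cusp in $W$.
\end{theorem}

\pf Fixed points form a closed subset of $W$. By Theorem \ref{limit}(3) it is enough to treat a maximal cusp $\rho_0\in W$ whose curves $P\supset Y$ are as in Lemma \ref{pants} on each component of $S$.

\medskip\noindent{\em Choosing the pockets.} For $\gamma\in P-Y$ let $Y_\gamma$ be the set of curves of $Y$ adjacent to $\gamma$, and let $Z_\gamma=S_{\{\gamma\}\cup Y_\gamma}$. This is a connected surface of complexity at least two. We fiber its Maskit slice by the map $p$ that forgets $z_\gamma$. For $c\in Y$ the surface $Z_{\gamma(c)}$ has complexity two.

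Start with the open sets $G_c=\cM(S_{\{c\}})\subset\C$ for $c\in Y$. By (M3), the product of the $G_c$ over $Y_\gamma$ lies in $p(\cM(Z_\gamma))$. Apply Proposition \ref{dense} to each $Z_\gamma$ in turn, shrinking the $G_c$ each time. We obtain for every $\gamma$ a pocket over the closure of this product, occupied everywhere on it. Then apply the proposition to each $Z_{\gamma(c)}$, to obtain a trap with disk $E_c\subset G_c$ and center $y_c$.

We now have a finite list of pockets $\Omega$, each belonging to some $\gamma$, with at least one for every $\gamma\in P-Y$. Each is a pocket over $E_\gamma=\prod_{c\in Y_\gamma}E_c$ and is occupied at $(y_c)$. Each circle $\partial E_c$ is covered by the interiors of finitely many closed disks $C$, on each of which some pocket belonging to $\gamma(c)$ is empty.

The components of $S_{Y\cup\{\gamma\}}$ are $Z_\gamma$ and the surfaces $S_{\{c\}}$ with $c\in Y-Y_\gamma$. So by (M3), for each $\Omega$ there is a point $z^\Omega\in\cM(S)$ that restricts to a point of $\Omega$ and has $z^\Omega_c=y_c$ for all $c\in Y$.

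\medskip\noindent{\em Moving them into $\cX$.} Apply Theorem \ref{limit}(1) to the points $z^\Omega$. Apply Theorem \ref{limit}(2) to the compact sets $\partial\Omega\cap p^{-1}(E_\gamma)$, and to $\overline\Omega\cap p^{-1}(C)$ whenever $\Omega$ is empty on one of the disks $C$. Let $U=\{|t_c|<\epsilon,\ c\in P\}$ be small enough for all of these applications, with $U\cap\partial\cD\subset W$.

Fix $n$ so large that these applications are valid when all $m_c\ge n$. We also ask that each $\theta_{c,m}$ with $m\geq n$ be injective, with modulus less than $\epsilon$, on a disk containing the $c$-coordinates of all the sets above. Define
$$V=\{\rho\in U\mid t_c(\rho)\in\theta_{c,n}(\operatorname{int}E_c)\mbox{ for all }c\in Y\},$$
and on $V$ put $\zeta_c=\theta_{c,n}^{-1}\circ t_c$. Let $\rho_*\in V$ be the point with $\zeta_c=y_c$ for $c\in Y$ and $t_\gamma=0$ for $\gamma\in P-Y$.

Let $\Omega$ belong to $\gamma$ and let $m\ge n$. Define $\Omega_m$ to be the set of $\rho\in V$ such that
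$$t_\gamma(\rho)=\theta_{\gamma,m}(\zeta)\quad\mbox{for some }\zeta\mbox{ with }\left(\zeta,(\zeta_c(\rho))_{c\in Y_\gamma}\right)\in\Omega.$$
This set is open. By our choices its frontier in $V$ is disjoint from $\cK$.

Let $\m$ equal $n$ on $Y$ and $m$ on $P-Y$. Then $\psi_\m(z^\Omega)\in\cD\cap\Omega_m$. Move the $\gamma$-coordinate of $z^\Omega$ along a ray until we first reach $\partial\Omega$. The image under $\psi_\m$ ends outside $\cK$, so it passes through a point $\rho_m\in\partial\cD\cap\Omega_m$. As $m\to\infty$ we have $\rho_m\to\rho_*$. In particular $\rho_*\in W$.

\medskip\noindent{\em The point $\rho_*$ cannot leave $V$.} Suppose that $H_\tau(\rho_*)\in V$ for all $\tau\le\tau_0$. For large $m$ the paths $H_\tau(\rho_m)$, $\tau\leq\tau_0$, also lie in $V$. They lie in $\cK$, so they cannot cross the frontier of $\Omega_m$, and they stay in $\Omega_m$. Along them $t_\gamma=O(m^{-2})$. If $\Omega$ is empty on one of the disks $C$, then $\zeta_c$ also stays outside $C$.

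Let $m\to\infty$ and use every pocket on the list. We find that for $\tau\le\tau_0$ the point $H_\tau(\rho_*)$ lies in
$$V_0=\Big\{t_\gamma=0\mbox{ for all }\gamma\in P-Y,\quad\zeta_c\in E_c-\bigcup\operatorname{int}C\mbox{ for all }c\in Y\Big\},$$
where the union is over the disks that cover $\partial E_c$. This is a compact subset of $V$ that does not depend on $\tau_0$. So the set of such $\tau_0$ is both open and closed, and $H_\tau(\rho_*)\in V$ for all $\tau$.

Thus $\rho_*$ and its whole trajectory lie in $U$. Letting $\epsilon\to0$ gives $H_\tau(\rho_0)=\rho_0$. \eproof

\noindent{\bf Proof of Theorems \ref{main} and \ref{general}:} McMullen \cite{McM} proved that maximal cusps are dense in the boundary of a Bers slice. Canary, Culler, Hersonsky and Shalen \cite{CCHS} proved the same for the space of convex cocompact structures on $N$ when $\partial N$ is connected. In both papers the approximating groups are obtained by pinching, so they are maximal cusps in our sense. With Theorem \ref{fixed} this gives Theorem \ref{main} and Theorem \ref{general}(2).

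The first assertion of Theorem \ref{general}(1) is the case $W=\partial\cD$ of Theorem \ref{fixed}. If $\partial N$ is incompressible and $(N;S)$ is relatively acylindrical, every pants decomposition of $S$ gives a maximal cusp. There are then at least two of them, so the identity is not homotopic to a constant. \eproof

\noindent{\bf Proof of Corollary \ref{cor}:} In dimension zero the closure is a point, and in dimension one it is a disk \cite{Min}. Assume that the dimension is at least two. Let $f\colon\overline{B_X}\to L$ be a homotopy equivalence with homotopy inverse $g$, and let $\rho\in\partial B_X$.

Suppose that some neighborhood of $f(\rho)$ is contractible in $L$. Then on a neighborhood $W$ of $\rho$ in $\partial B_X$ the inclusion is homotopic to $g\circ f$, and hence to a constant. By Theorem \ref{main}, $W$ is a single point. This is impossible, since maximal cusps are dense in $\partial B_X$ and, by Theorem \ref{limit}(3), none is isolated.

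So $L$ is not a CW complex, and in particular it is not a point. If $L=\overline{B_{X'}}$ is another Bers compactification of dimension at least two, the same argument shows that $f(\partial B_X)\subset\partial B_{X'}$ and $g(\partial B_{X'})\subset\partial B_X$. By Theorem \ref{main} these two restrictions are inverse to each other. \eproof

\end{document}
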